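\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\mathfrak d}

\begin{document}

\title[Shocks of the zero-range process in higher dimensions]{On the roughening of shocks in the multidimensional asymmetric zero-range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider totally asymmetric zero-range processes on $\Z^d$, $d\ge2$, with concave rate, starting from a step profile which is a shock of the hydrodynamic equation. We show that the shock front is sharp on the lattice scale, uniformly in time, and that a second class particle follows it. The fluctuations of this particle across the front are Gaussian of order $t^{1/4}$ for $d=2$ and of order $\sqrt{\log t}$ for $d=3$, with an explicit variance. They stay bounded for $d\ge4$. Thus the front is an Edwards--Wilkinson-type interface, rough in dimensions two and three and rigid above. For the opposite step, which gives a rarefaction fan, we prove that the second class particle has an almost sure speed in every dimension $d\ge2$.
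\end{abstract}

\maketitle

\section{Introduction}

On large scales, the density of an attractive asymmetric particle system solves a scalar conservation law \cite{R91}. A second class particle, that is, a single discrepancy between two coupled copies of the system, is the microscopic counterpart of a characteristic of this law. The basic test of this correspondence is a step initial profile. If the step opens into a rarefaction fan, the particle has to choose one of many characteristics. If the step is a shock, the particle should mark the microscopic position of the shock.

In one dimension much is known about both cases. For the fan, Ferrari and Kipnis \cite{FK} found the limiting law of the speed in the totally asymmetric exclusion process. Gon\c{c}alves \cite{G} treated zero-range processes, and Bal\'azs and Nagy \cite{BN} a wider class of models. Almost sure limits were obtained in \cite{MG,G,ABGM,ACG}, and general initial data for exclusion are studied in \cite{BD}. For the shock, the work of Wick \cite{W}, Ferrari, Kipnis and Saada \cite{FKS}, Ferrari \cite{F} and Ferrari and Fontes \cite{FF} shows, for exclusion and constant-rate zero-range processes, that the shock is sharp and has Gaussian fluctuations of order $\sqrt t$. Rezakhanlou \cite{R95} proved that second class particles follow characteristics and shocks on the macroscopic scale.

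In dimension $d\ge2$ a shock is a hypersurface. It is pushed by the density fluctuations that reach it from both sides, and it is smoothed by the transversal motion of the particles. It should therefore fluctuate like a $(d-1)$-dimensional Edwards--Wilkinson interface \cite{EW}, with width $t^{1/4}$ for $d=2$, $\sqrt{\log t}$ for $d=3$ and $O(1)$ for $d\ge4$. The exponent $1/4$ was observed in simulations of the planar exclusion process by Alexander, Cheng, Janowsky and Lebowitz \cite{ACJL}; see also \cite{vB}. To our knowledge this picture has not been proved for any particle system. The one-dimensional arguments rest on the ordering of particles on the line and on height functions, and neither is available.

Here we prove it for totally asymmetric zero-range processes with any concave, nonlinear rate. We determine the order of the fluctuations in every dimension $d\ge2$, and their limiting law and variance when they diverge. We also prove that the second class particle has an almost sure speed in the rarefaction fan for $d\ge2$. No exact solvability is used beyond the product invariant measures and Burke's theorem.

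The main step is to show that the front is sharp. We use the number of departures from each site in place of the height function. It obeys a comparison principle, which comes from the stack construction of Diaconis and Fulton \cite{DF} and from estimates in the style of internal diffusion limited aggregation \cite{LBG}. A barrier argument, as for monotone numerical schemes \cite{BS}, then shows that a diffuse front contracts, up to a small density of misplaced particles. To remove these particles we compare each of them with a batch of second class particles. This idea is due to Rezakhanlou \cite{R95} and was also used in \cite{ACG}; in our setting the batch is produced by the randomness of the particle's own path. Together the two steps halve the thickness of the front, and we iterate them down to the lattice scale. The position of a sharp front can then be read from equilibrium fluctuations, as in \cite{FF}.

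The proofs use the concavity of the rate and the total asymmetry of the jumps. Partially asymmetric jumps and the exclusion process remain open.

The paper is organized as follows. Section 2 describes the model and states the results. Section 3 compares the particle system with its hydrodynamic equation, and Section 4 computes the speed of a second class particle in an arbitrary configuration of nearly constant density. Sections 5, 6 and 7 contain the proofs of the three theorems.

\section{Statement of results}

\subsection{The dynamics}
Let $d\ge2$ and $k=d-1$. We call the first coordinate $n(x)$ of a site $x\in\Z^d$ its \emph{layer}, and $|x|$ is the maximum norm. Let $p$ be a probability with finite support in $\{1\}\times\Z^k$, and assume that the differences of points of its support generate $\{0\}\times\Z^k$. The usual totally asymmetric walk with steps $e_1,\dots,e_d$ has this form when $x_1+\dots+x_d$ is taken as the first coordinate.

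The rate $g:\mathbb N_0\to\mathbb R_+$ is non-decreasing, concave and not linear, with $g(0)=0$ and $g(1)=1$. The constant rate $g(m)=\mathbf 1\{m\ge1\}$ is an example. The zero-range process \cite{A} has generator
\[
\mathcal Lf(\xi)=\sum_{x,e}p(e)\,g(\xi(x))\,[f(\xi^{x,x+e})-f(\xi)],
\]
where $\xi^{x,x+e}$ is obtained by moving a particle from $x$ to $x+e$. We write $u^\xi(x,t)$ for the number of departures from $x$ up to time $t$.

Let $p_j$ be the $j$-th convolution power of $p$. The probability that a $p$-walk from $x$ passes through $x'$ is $G(x,x')=p_j(x'-x)$ if $j=n(x')-n(x)\ge0$, and zero otherwise. If $\Sigma$ is the covariance matrix of the last $k$ coordinates of a step, then
\[
\gamma_j:=\sum_xp_j(x)^2\sim(4\pi j)^{-k/2}(\det\Sigma)^{-1/2}.
\]
We put $\Gamma(s)=\sum_{0\le j<s}\gamma_j$.

\subsection{Invariant measures and characteristics}
For $\theta>0$ let $\nu_\theta$ be the product measure of density $\theta$ whose marginal gives to $m$ a weight proportional to $F(\theta)^m/(g(1)\cdots g(m))$. It is invariant, and $F(\theta)$ is the mean of $g(\xi(0))$. Let $\chi(\theta)$ be the variance of $\xi(0)$. Then $F'=F/\chi\in(0,1]$, and $F''<0$ by \cite[Appendix]{BKS}.

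For profiles that depend only on the layer, the hydrodynamic equation is $\partial_t\theta+\partial_nF(\theta)=0$. Fix $0<\lambda<\rho<\infty$ and put
\[
\delta=\rho-\lambda,\qquad v=\frac{F(\rho)-F(\lambda)}{\delta},\qquad v_\theta=F'(\theta).
\]
Then $v_\rho<v<v_\lambda$. The step from $\lambda$ up to $\rho$ is a shock of speed $v$, and the step from $\rho$ down to $\lambda$ opens into a rarefaction fan.

\subsection{Couplings and discrepancies}
In the basic coupling, each site carries a Poisson process of marks $(t,r,e)$ with intensity $dt\,dr\,p(de)$. At a mark of $x$ with $r\le g(\xi(x))$, a particle jumps to $x+e$. This coupling preserves the order of configurations.

If a particle is added to $\xi$, the resulting discrepancy is a \emph{second class particle}. It moves only at marks that $\xi$ does not use, at rate $\dot g(\xi(x))$, where $\dot g(m)=g(m+1)-g(m)\in[0,1]$. Its joint law with $\xi$ is therefore that of a \emph{walker in the environment} $\xi$, defined as follows. Take a $p$-walk $S_0,S_1,\dots$, called the path, and for each $j$ a rate one clock with uniform marks in $[0,1]$, all independent of $\xi$. The walker moves from $S_j$ to $S_{j+1}$ when the $j$-th clock rings with a mark below $\dot g(\xi_t(S_j))$. Since $\dot g$ is non-increasing, we have:
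\begin{itemize}
\item[(M)] Let two walkers share their path and clocks. Suppose that whenever they are at the same site, the environment of the first has at most as many particles there as that of the second. If the first is at least as far along the path as the second at some time, it remains so.
\end{itemize}

Let $\zeta^\theta$, $\theta>0$, be stationary processes with laws $\nu_\theta$. We couple them monotonically at time zero, independently at each site, and run them under the basic coupling.

\subsection{Statement of results}
Let $\eta$ start from $\zeta_0^\lambda$ on the layers $n\le0$ and from $\zeta^\rho_0$ on the layers $n\ge1$, under the basic coupling. Let $X_t$ be a second class particle added to $\eta$ at the origin. We realize it as a walker whose path $S$ and clocks are independent of everything else, and we put $N_t=n(X_t)$.

We have $\zeta^\lambda\le\eta\le\zeta^\rho$. Define
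\[
A=\eta-\zeta^\lambda,\qquad B=\zeta^\rho-\eta,\qquad D=A+B=\zeta^\rho-\zeta^\lambda,
\]
and let $u^A,u^B,u^D$ be the corresponding differences of departure counts. Initially the $A$-particles are ahead of the front and the $B$-particles are behind it. Put
\[
a(x,t)=\sum_{x'}G(x',x)A_t(x'),\qquad b(x,t)=u^B(x,t),\qquad Y=a-b.
\]
Thus $a$ is the expected number of $A$-particles that have still to leave $x$, and $b$ is the number of $B$-particles that have already left it. The first result says that the front is the zero set of $Y$, up to an error of order one.

\begin{theorem}\label{sharp}
There are $c,C>0$ with the following property. Let $t>0$, $|n-vt|\le vt/2$ and $K\ge1$, and let $x$ be either a fixed site of layer $n$ or the site $S_n$. Outside an event of probability at most $C\exp(-K^c)$:
\begin{itemize}
\item $\min\{a(x,t),b(x,t)\}\le CK$;
\item if $Y(x,t)\ge K$, then $\eta_t=\zeta^\rho_t$ within distance $cK$ of $x$, and $N_t<n$ in the case $x=S_n$;
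\item if $Y(x,t)\le-K$, then $\eta_t=\zeta^\lambda_t$ within distance $cK$ of $x$, and $N_t>n$ in the case $x=S_n$.
\end{itemize}
\end{theorem}

Our main result describes the fluctuations of the front. Let $\mathcal N$ be the standard normal distribution function, and put
\[
\sigma_t^2=\frac{\chi(\rho)-\chi(\lambda)-(\rho-\lambda)}{(\rho-\lambda)^2}\;\Gamma(vt).
\]
The prefactor is positive, as we shall see. So $\sigma_t$ is of order $t^{1/4}$ for $d=2$ and of order $\sqrt{\log t}$ for $d=3$, and it is bounded for $d\ge4$.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] Let $d=2$ or $d=3$. For every $z\in\mathbb R$,
\[
\lim_{t\to\infty}P(N_t\le vt+z\sigma_t)=\mathcal N(z).
\]
Moreover, the law of $\eta_t$ seen from a site of layer $\lfloor vt+z\sigma_t\rfloor$ converges weakly to $(1-\mathcal N(z))\nu_\lambda+\mathcal N(z)\nu_\rho$.
\item[(ii)] Let $d\ge4$. The family $\{N_t-vt\}_{t\ge0}$ is tight. Moreover, as $t\to\infty$ and then $R\to\infty$, the laws of $\eta_t$ seen from sites of the layers $\lfloor vt\rfloor-R$ and $\lfloor vt\rfloor+R$ approach $\nu_\lambda$ and $\nu_\rho$, respectively.
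\end{itemize}
\end{theorem}

For the constant rate, $F(\theta)=\theta/(1+\theta)$ and $\chi(\theta)=\theta(1+\theta)$. For two equally likely steps, $\gamma_j\sim(\pi j)^{-1/2}$. This gives:

\begin{corollary}
Consider the constant-rate process on $\Z^2$ with steps $e_1,e_2$ of probability $1/2$, and a shock across the line $x_1+x_2=1/2$. Let $N_t$ be the sum of the coordinates of the second class particle, and $v=[(1+\lambda)(1+\rho)]^{-1}$. Then $t^{-1/4}(N_t-vt)$ converges in distribution to a centered Gaussian variable with variance
\[
2\,\frac{\rho+\lambda}{\rho-\lambda}\sqrt{\frac v\pi}.
\]
\end{corollary}

The last result concerns the opposite step.

\begin{theorem}\label{fan}
Start instead from $\zeta^\rho_0$ on the layers $n\le0$ and from $\zeta^\lambda_0$ on the layers $n\ge1$, and add a second class particle at the origin. There are $c>0$ and a random variable $U\in[v_\rho,v_\lambda]$ such that, almost surely, $N_t=Ut+O(t^{1-c})$ and $X_t/t\to U\sum_ee\,p(e)$.
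\end{theorem}

\section{Comparison with the hydrodynamic equation}

\subsection{Standard estimates}
From now on $h$ is a large parameter. An event holds \emph{with high probability} (whp) if its probability is at least $1-C\exp(-h^c)$. Constants may depend on $g,p,\lambda,\rho$ and on the constants in the hypotheses. They never depend on $h$, on the configurations, or on the position in space and time. An intersection of polynomially many such events holds whp. Densities range over $I=[\lambda/2,2\rho]$.

\emph{Burke's theorem} \cite{K}. In $\zeta^\theta$, the departures from the sites of one layer are independent Poisson processes of rate $F(\theta)$. The occupation of one site is a stationary birth and death chain with birth rate $F(\theta)$ and death rates $g$. This chain has a spectral gap. Hence it is empty during a fixed positive fraction of a time interval of length $\ell$, except with probability $Ce^{-c\ell}$.

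\emph{Speed bound.} If we build a configuration by adding one particle at a time, every particle becomes a walker. So the particles follow independent paths and jump at rate at most one. In particular, suppose that $\xi_0(x')\le Ch+|x'-x|$ for all $x'$, and that $s\ge h^{1/2}$. Deleting the particles that are $3s$ or more layers behind $x$ leaves $u^\xi(x,s)$ unchanged whp, and changes its mean by $O(1)$.

\emph{Kernel bounds.} Let $\nabla$ denote a unit difference within a layer. For $m=0,1,2$, the usual random walk estimates give
\begin{equation}\label{kernel}
\|\nabla^mp_j\|_1\le C(1+j)^{-m/2},\qquad\|\nabla^mp_j\|_\infty\le C(1+j)^{-(m+k)/2}.
\end{equation}
Hence $\|\nabla^mp_j\|_2^2\le C(1+j)^{-m-k/2}$.

\emph{Concentration.} Let $s\ge h^{1/2}$. By the inequalities of Bernstein and Freedman, each of the following is whp at most $s^{1/2}h^{0.01}$ in absolute value:
\begin{itemize}
\item a centered linear combination, with bounded coefficients and variance at most $Cs$, of independent Poisson, Bernoulli or $\nu_\theta$-distributed variables;
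\item the supremum of a martingale with bounded increments whose conditional variances add up to at most $Cs$ whp.
\end{itemize}

\emph{Routing noise.} Fix $x$. To a jump from $x'\ne x$ to $x'+e$ we assign the number $G(x'+e,x)-G(x',x)$. Averaged over $e$, it has mean zero and some variance $\omega(x',x)$. We have
\begin{equation}\label{omega}
\sum_{x':\,n(x')=n(x)-j}\omega(x',x)=\gamma_{j-1}-\gamma_j\le Cj^{-1-k/2},\qquad\sum_{x'}\omega(x',x)\le1.
\end{equation}
Let $M^\xi(x,t)$ be the sum of these numbers over the jumps of $\xi$ up to time $t$. It is a martingale. When the sums below are finite,
\begin{equation}\label{cons}
\sum_{x'}G(x',x)\xi_t(x')=\sum_{x'}G(x',x)\xi_0(x')-u^\xi(x,t)+M^\xi(x,t).
\end{equation}
The same holds for differences of ordered processes, such as $A$. The $A$-jumps are among the jumps of $\zeta^\rho$. So over a time interval of length $Ch$, the conditional variances of $M^A(x,\cdot)$ add up to at most a convex combination of Poisson variables of mean at most $Ch$. By Jensen's inequality for exponential moments, this is whp at most $Ch$. The increments of $M^A(x,\cdot)$ over that interval are then whp at most $h^{0.52}$.

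\subsection{Potentials}
The \emph{cone} $\cC(x,R)$ is the set of sites $x'$ with $G(x',x)>0$ and $n(x')>n(x)-R$. A particle that leaves it never returns. Its \emph{base} consists of the predecessors of its first layer. Put $PZ(x')=\sum_ep(e)Z(x'-e)$. A \emph{potential} of a function $\xi$ on a cone $\cC$ is a function $Z$, defined on $\cC$ and its base, such that $Z=PZ+\xi$ on $\cC$. The function $G_\cC\xi(x')=\sum_{x''\in\cC}G(x'',x')\xi(x'')$ is the potential that vanishes on the base. The function $\theta n(\cdot)$ is a potential of the constant $\theta$, and $a(\cdot,t)$ is a potential of $A_t$.

\begin{lemma}\label{onestep}
Let $\theta\in I$, $s\ge h^{1/2}$ and $3s\le R\le Ch$. Let $\xi_0$ be supported in $\cC=\cC(x,R)$, and let $Z$ be a potential of $\xi_0-\theta$ on $\cC$ with $|Z|\le Ch$.
\begin{itemize}
\item[(a)] If $Z\le0$, then whp $u^\xi(x,s)\ge F(\theta)s+Z(x)-h^{0.6}$.
\item[(b)] If $Z\ge0$, then whp $u^\xi(x,s)\le F(\theta)s+Z(x)+h^{0.6}$.
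\end{itemize}
\end{lemma}

\begin{proof}
We use a different construction of the process. Departure times are given by marks $(t,r)$ as before, but each site has a stack of independent steps, and its $i$-th departure uses the $i$-th entry.

Let $\sigma,\sigma'$ be configurations on $\cC$. Starting from $\sigma$, go through the layers in increasing order. At each site $x'$, move out the particles in excess of $\sigma'(x')$, using the first entries of its stack. Let $m(x')$ be the number of particles moved, and let $\sigma''\le\sigma'$ be the final configuration. Run one process from $\sigma$ with the full stacks, and one from $\sigma''$ with the unused entries and the same marks. Then
\begin{equation}\label{abel}
u^\sigma\le m+u^{\sigma''}\quad\text{at all sites and times}.
\end{equation}
Indeed, suppose that this holds at some time, with equality at $x'$. Then the second process has at least as many particles at $x'$ as the first, so it uses every mark at $x'$ that the first uses. The unused entries are independent of $m$ and $\sigma''$. Hence, conditionally on these, $u^{\sigma''}$ is stochastically smaller than $u^{\sigma'}$.

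Suppose now that $h^{0.54}\le G_\cC(\sigma-\sigma')\le C_1h$ on $\cC$. Let $M(x')$ be the routing noise of the above moves, counting at most $2C_1h$ moves from each site. By \eqref{omega}, whp $|M|\le h^{0.52}$ on $\cC$. On this event, induction over the layers gives
\begin{equation}\label{topple}
m=G_\cC(\sigma-\sigma')+M\in(0,2C_1h].
\end{equation}
Indeed, if \eqref{topple} holds on the previous layers, then the right-hand side at $x'$ is the number of particles at $x'$ before its move, minus $\sigma'(x')$.

Let $\zeta$ be an independent sample of $\nu_\theta$, restricted to $\cC$. Whp $|G_\cC(\zeta-\theta)|\le h^{0.52}$ on $\cC$. By Burke's theorem and the speed bound, whp $|u^\zeta(x,s)-F(\theta)s|\le h^{0.52}$.

For (a), take $\sigma'=\xi_0$, and obtain $\sigma$ from $\zeta$ by adding $\lceil-PZ+h^{0.55}\rceil$ particles at each site of the first layer. Whp $G_\cC(\sigma-\sigma')=-Z+h^{0.55}+O(h^{0.52})$. Since $u^\sigma$ is stochastically larger than $u^\zeta$, the claim follows from \eqref{abel} and \eqref{topple}.

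For (b), take $\sigma'=\zeta$, and obtain $\sigma$ from $\xi_0$ by adding $\lceil PZ+h^{0.55}\rceil$ particles at each site of the first layer. Whp $G_\cC(\sigma-\sigma')=Z+h^{0.55}+O(h^{0.52})$, and we conclude in the same way.
\end{proof}

\begin{lemma}\label{barrier}
Let $h^{0.9}\le T\le Ch$. Let $\xi_0$ be any configuration, with a potential $Z$ on $\cC(x,5T)$ of oscillation at most $Ch$. Let $\Phi(n,t)$ be a $C$-Lipschitz function such that $\partial_n\Phi$ takes values in $I$, is $Ch^{-0.9}$-Lipschitz in $(n,t)$, and satisfies
\[
\partial_t\Phi+F(\partial_n\Phi)\ge0\quad\text{almost everywhere}.
\]
If $Z\le\Phi(n(\cdot),0)$, then whp
\[
Z(x)-u^\xi(x,t)\le\Phi(n(x),t)+h^{0.9}\qquad\text{for all }t\le T.
\]
\end{lemma}

\begin{proof}
Delete the particles outside the cone, which only decreases $u^\xi$. Raise $Z$ by a constant so that it touches $\Phi(n(\cdot),0)$. Let $Z_t$ be the potential of $\xi_t$ that agrees with $Z$ on the base. By \eqref{cons}, $Z_t=Z-u^\xi+M^\xi$.

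The number of paths through a given site of the cone is a sum of independent indicators, with mean at most $Ch$. So whp $u^\xi\le Ch$ and $|M^\xi|\le h^{0.52}$ throughout the cone, at all times. In particular $|Z_t-\Phi|\le Ch$ for $t\le T$.

Put $s=h^{3/4}$. Suppose that $Z_t\le\Phi(n(\cdot),t)+E$ on $\cC(x',3s)$ and its base, with $0\le E\le h$. Put $n'=n(x')$ and $\theta=\partial_n\Phi(n',t)$. Since $s^2h^{-0.9}=h^{0.6}$, the function
\[
Z_t-\Phi(n',t)-\theta\,(n(\cdot)-n')-E-Ch^{0.6}
\]
is a nonpositive potential of $\xi_t-\theta$ on this smaller cone. By the Markov property and Lemma \ref{onestep}(a), whp
\[
Z_{t+s}(x')\le\Phi(n',t)-F(\theta)s+E+Ch^{0.6}\le\Phi(n',t+s)+E+Ch^{0.6}.
\]
Each step reduces the depth of the region where the bound holds by at most $3s+1$, so $x$ stays in this region up to time $T$. There are at most $Ch^{1/4}$ steps, and the total error is at most $Ch^{0.85}$. Intermediate times add $O(s)$, because $u^\xi$ is non-decreasing.
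\end{proof}

\section{Second class particles in flat configurations}

Put $\alpha=1/(100d)$ and
\[
\tau=h^{1-\alpha},\qquad\Delta=h^{1-2\alpha},\qquad J=\lceil h^{1-3\alpha}\rceil,\qquad\varepsilon=h^{-0.04},\qquad H=h^{0.91}.
\]
We say that a configuration $\xi$ is \emph{$\theta$-flat at $x$} if $\xi(x')\le h+|x'-x|$ for all $x'$, and if
\[
Z^\circ(x'):=\sum_{x'':\,n(x'')>n(x)-12\tau}G(x'',x')\,(\xi(x'')-\theta)
\]
satisfies $|Z^\circ(x')|\le H$ whenever $|x'-x|\le h^{1-\alpha/2}$.

The next lemma applies to \emph{every} flat configuration. This matters because the configuration around a second class particle need not be typical for any equilibrium.

\begin{lemma}\label{block}
Let $\theta\in[\lambda,\rho]$ and let $\xi_0$ be $\theta$-flat at $x$. Let $W(s)$ be the number of steps made up to time $s$ by a walker in $\xi$ started at $x$. Then
\[
P\big(W(\tau)\le v_\theta\tau-2\Delta,\ W(\Delta)\ge2J\big)+P\big(W(\tau)\ge v_\theta\tau+5J\big)\le Ch^{-\alpha}.
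\]
\end{lemma}

\begin{proof}
Assume $n(x)=0$ and let $S$ be the path. Fix a smooth non-decreasing function $\Theta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

Given a layer $n'\le2\tau$, let $\cW$ be the set of its sites $x'$ with $G(x,x')>0$ that lie within distance $\tau^{1/2}h^\alpha$ of $E S_{n'}$. Then $P(S_{n'}\notin\cW)\le Ch^{-\alpha}$. We have $G(x,x'')\le CJ^{-k/2}$ for $n(x'')\ge J$, and our choice of exponents gives
\begin{equation}\label{num}
J^{-k/2}\,|\cW|\,\frac{h^{0.92}}{\varepsilon J}\le Ch^{-0.04+(2k+3)\alpha}\le Ch^{-\alpha}.
\end{equation}
For $x'\in\cW$, the function $Z=\theta n(\cdot)+Z^\circ$ is a potential of $\xi_0$ on $\cC(x',11\tau)$. Lemma \ref{onestep}(b), applied to $Z^\circ+H$, and the speed bound give
\begin{equation}\label{up}
Eu^\xi(x',\tau)\le F(\theta)\tau+CH.
\end{equation}

\emph{The walker is not too slow.} Take $n'=\lfloor v_\theta(\tau-\Delta)\rfloor$ and $m=\lfloor\varepsilon J\rfloor$. At time $\Delta$, add one particle at each site of the layers $J+1,\dots,J+m$. Call this batch $\beta$ and the new process $\xi^+$. We claim that for $x'\in\cW$, whp
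\begin{equation}\label{plus}
u^{\xi^+}(x',\tau)\ge F(\theta)\tau+m-Ch^{0.92}.
\end{equation}
We may delete the particles outside $\cC=\cC(x',11\tau)$, and we define $Z_t$ as in the proof of Lemma \ref{barrier}. That lemma, with a linear $\Phi$, shows that whp $Z_\Delta\le\theta n(\cdot)-F(\theta)\Delta+CH$ on $\cC(x',5\tau)$ and its base. We apply it again from time $\Delta$, to the potential $Z_\Delta+G_\cC\beta$ and the function
\[
\Phi(n,t)=\theta n-F(\theta)(\Delta+t)+m\,\Theta\Big(\frac{n-v_\theta t}J\Big)+C\varepsilon^2t+CH.
\]
The differential inequality holds by Taylor's formula. At $(n',\tau-\Delta)$ the term with $\Theta$ vanishes, while $G_\cC\beta(x')=m$. Since $Z_\Delta(x')=\theta n'-u^\xi(x',\Delta)+O(H)$ and $\varepsilon^2\tau\le h^{0.92}$, this proves \eqref{plus}.

Let $\psi(x'',x')$ be the probability that a walker in $\xi$, started at $x''$ at time $\Delta$, has left $x'$ by time $\tau$. Add the particles of $\beta$ one at a time. Each of them is a walker in an environment at least as large as $\xi$. By (M),
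\[
E[u^{\xi^+}(x',\tau)-u^\xi(x',\tau)]\le\sum_{x''}\beta(x'')\psi(x'',x').
\]
Together with \eqref{up} and \eqref{plus}, this gives
\begin{equation}\label{defect}
\sum_{x''}\beta(x'')\,[G(x'',x')-\psi(x'',x')]\le Ch^{0.92}.
\end{equation}
The bracket is the probability that the path passes through $x'$ but the walker has not left $x'$ by time $\tau$.

Fix $J<j\le J+m$. On the event $\{W(\Delta)\ge2J,\ W(\tau)\le n'\}$, property (M) shows that the walker started at $S_j$ at time $\Delta$, with the same path and clocks, has not left $S_{n'}$ by time $\tau$. Therefore the probability of this event, intersected with $\{S_{n'}\in\cW\}$, is at most
\[
\sum_{n(x'')=j}G(x,x'')\sum_{x'\in\cW}[G(x'',x')-\psi(x'',x')].
\]
Averaging over $j$ and using \eqref{defect} and \eqref{num}, we obtain the bound $Ch^{-\alpha}$.

\emph{The walker is not too fast.} Now take $n'=\lceil v_\theta\tau\rceil+3J$. At time zero, remove each particle of the layers $J+1,\dots,2J$ independently with probability $\varepsilon$. Call the removed batch $\beta$ and the new process $\xi^-$. Let $x'\in\cW$ and $\cC=\cC(x',11\tau)$. By flatness and concentration, whp $G_\cC\beta=\varepsilon\theta J+O(H)$ on the layers $n\ge2J$. Apply Lemma \ref{barrier} to $Z-G_\cC\beta$ and
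\[
\Phi(n,t)=\theta n-F(\theta)t-\varepsilon\theta J\,\Theta\Big(\frac{n-2J-v_\theta t}J\Big)+C\varepsilon^2t+CH.
\]
At $(n',\tau)$ the function $\Theta$ equals one, so whp $u^{\xi^-}(x',\tau)\ge F(\theta)\tau-Ch^{0.92}$.

Define $\psi$ as before, but with starting time zero. Each removed particle is a walker in an environment smaller than $\xi$. So (M) and \eqref{up} give
\[
\varepsilon\sum_{J<n(x'')\le2J}\xi_0(x'')\psi(x'',x')\le E[u^\xi(x',\tau)-u^{\xi^-}(x',\tau)]\le Ch^{0.92}.
\]
If $W(\tau)>n'$, then for each $j\le2J$ the walker started at $S_j$ at time zero has also left $S_{n'}$ by time $\tau$. Put $\Xi=\sum_{J<j\le2J}\xi_0(S_j)$. It follows from \eqref{num} that
\[
E\big[\Xi\,;\ W(\tau)>n',\ S_{n'}\in\cW\big]\le CJ^{-k/2}|\cW|\,h^{0.92}/\varepsilon\le CJh^{-\alpha}.
\]

It remains to show that $P(\Xi<\theta J/2)\le Ch^{-\alpha}$. Let $\check p(e)=p(-e)$. Since $p*\check p$ is symmetric, \eqref{kernel} gives $\|p_j-p_j*p*\check p\|_1\le C/(1+j)$. Write $\xi_0-\theta=Z^\circ-PZ^\circ$ and sum by parts. For $0\le i\le\ell\le2J$ we obtain
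\[
E\Big[\sum_{j=i}^\ell\xi_0(S_j)\,\Big|\,S_0,\dots,S_i\Big]=\theta(\ell-i)+O(H\log h).
\]
Hence $E\Xi=\theta J+O(H\log h)$ and
\[
E\Xi^2\le2\sum_{J<i\le2J}E\xi_0(S_i)\,\big[\theta(2J-i)+CH\log h\big]=\theta^2J^2+O(JH\log h).
\]
Chebyshev's inequality completes the proof.
\end{proof}

Consider now a walker $W_t$ in an environment $\xi$, and the times $s_l=s_0+l\tau$ for $0\le l\le Ch/\tau$. We call the block $[s_l,s_{l+1}]$ \emph{$\theta$-regular} if two conditions hold:
\begin{itemize}
\item $\xi_{s_l}$ is $\theta$-flat at $W_{s_l}$;
\item in each subinterval of the block of length $h^\alpha/3$, each site within distance $h^{1-\alpha/2}$ of $W_{s_l}$ is empty for a time at least $h^{\alpha/2}$.
\end{itemize}

\begin{lemma}\label{many}
Let $\theta\in[\lambda,\rho]$. Conditionally on the past up to time $s_0$, the following holds whp. The walker makes at most $2\tau$ steps in each block, and
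\[
|n(W_{s_j})-n(W_{s_i})-v_\theta(s_j-s_i)|\le h^{1-\alpha/2}
\]
whenever all the blocks between $s_i$ and $s_j$ are $\theta$-regular.
\end{lemma}

\begin{proof}
The first claim is the speed bound. Whp the jump rate of the walker, integrated over any one of its holding periods after $s_0$, is less than $h^{\alpha/2}$. The rate equals one at an empty site. So in a regular block each holding period lasts at most $h^\alpha/3$, and the walker makes at least $2J$ steps in the first $\Delta$ units of time.

Call a block exceptional if it begins with a flat configuration and one of the two events of Lemma \ref{block} occurs in it. By the Markov property, the number of exceptional blocks is dominated by a binomial variable with parameters $Ch^\alpha$ and $Ch^{-\alpha}$. So it is whp at most $h^{\alpha/3}$. An exceptional block contributes an error of at most $2\tau$, and any other regular block an error of at most $2\Delta$. The total is at most $2h^{1-2\alpha/3}+Ch^{1-\alpha}$.
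\end{proof}

\section{Proof of Theorem \ref{sharp}}

Write $n_0,t_0$ for $n,t$, and put $x_0=S_{n_0}$ and $Y_0=Y(x_0,t_0)$. The path $S$ is independent of the environment, whose law is invariant under translations within the layers. So it suffices to treat this case, and we may regard $x_0$ as fixed when we estimate events that concern the environment.

Let $\Lambda$ be a large constant, depending only on $g,p,\lambda,\rho$. For $0\le t\le t_0$ define
\[
L(x,t)=Y_0+\delta(n(x)-n_0)+\delta v(t_0-t),\qquad\dd(x,t)=\max\Big\{\frac{|x-x_0|}{\Lambda^2},\frac{t_0-t}\Lambda\Big\}.
\]
We also write $L(n,t)$, since $L$ depends on $x$ only through its layer. Let $\cH(h)$ be the property that, for all $x$ and all $0\le t\le t_0$:
\begin{itemize}
\item $A_t(x)=0$ if $L(x,t)\le-\max\{h,\dd(x,t)\}$;
\item $B_t(x)=0$ if $L(x,t)\ge\max\{h,\dd(x,t)\}$;
\item $|L(X_t,t)|<\max\{h,\dd(X_t,t)\}$.
\end{itemize}
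Almost surely, $\cH(h)$ holds for all large $h$. Indeed, the $A$-particles stay in the positive layers, and $X$ makes finitely many jumps. By the speed bound, for any $c>0$ the $B$-particles reach only finitely many sites with $n(x)\ge c|x-x_0|$ before time $t_0$.

\begin{proposition}\label{halve}
There is an event $\mathcal G(h)$, which holds whp uniformly in $n_0$ and $t_0$, on which $\cH(h)$ and $|Y_0|\le4h$ imply $\cH(h/2)$.
\end{proposition}

\begin{proof}
The event $\mathcal G(h)$ is the intersection of the events of high probability used below. None of them refers to $\cH(h)$ or to the value of $Y_0$. Put
\[
t_1=\max\{0,t_0-2\Lambda h\},\qquad\mathcal R=\{|x-x_0|\le3\Lambda^2h\}\times[t_1,t_0],
\]
and call $s_l=t_1+l\tau$ the grid times. For $\theta\in\{\lambda,\rho\}$ and $|x-x_0|\le h^2$, the following hold whp:
\begin{itemize}
\item at the grid times and at $t_0$, for all $r\le Ch$, the sum $\sum_{x'\in\cC(x,r)}G(x',x)\zeta^\theta(x')$ is within $h^{0.6}$ of its mean, and $\zeta^\rho(x')\le h+|x'-x|$ for all $x'$;
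\item the increments of $u^{\zeta^\theta}(x,\cdot)$ and $M^A(x,\cdot)$ within $[t_1,t_0]$ are within $h^{0.6}$ of their means;
\item $\zeta^\rho(x)$, and hence any smaller environment, is empty as often as is required of a regular block.
\end{itemize}
From now on assume $\cH(h)$ and $|Y_0|\le4h$.

\emph{Step 1: rough bounds.} Let $(x,t)\in\mathcal R$, so that $\dd(x,t)\le3h$. Let $x'$ be $i$ layers behind $x$, with $G(x',x)>0$. Then $L(x',t)=L(x,t)-\delta i$, and $\dd(x',t)\le3h+\delta i/2$ if $\Lambda$ is large. So $A_t(x')=0$ unless $\delta i/2<L(x,t)+3h$. Similarly, $L(x,t-s)=L(x,t)+\delta vs$ and $\dd(x,t-s)\le3h+\delta vs$. Using $A\le D$, we obtain on $\mathcal R$, at the grid times and at $t_0$,
\begin{equation}\label{rough}
a=0\ \text{ if }L\le-3h,\qquad a\le13h\ \text{ if }L\le3h,\qquad b=0\ \text{ if }L\ge3h.
\end{equation}

\emph{Step 2: $Y$ is almost linear.} We claim that
\begin{equation}\label{lin}
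|Y-L|\le h^{0.8}\qquad\text{on }\mathcal R\cap\{n(x)\ge1\}.
\end{equation}
By \eqref{cons} applied to $A$,
\begin{equation}\label{Yform}
Y(x,t)=a(x,0)-u^D(x,t)+M^A(x,t).
\end{equation}
Hence $Y(x,t)-Y(x,t_0)=\delta v(t_0-t)+O(h^{0.6})$, and it remains to treat $t=t_0$. The $B$-particles in the positive layers all come through layer $0$, where $B=D$. Applying \eqref{cons} to them, we find
\[
Y(x,t_0)=\sum_{n(x')\ge1}G(x',x)D_{t_0}(x')-\sum_{n(x')=0}G(x',x)u^D(x',t_0)-M^B(x,t_0),
\]
where $M^B$ counts only the jumps from the layers $n\ge0$.

Subtract the same identity at $x_0$. Let $f_r$ be the restriction of $G(\cdot,x)-G(\cdot,x_0)$ to the layer $n_0-r$. We always have $\|f_r\|_2\le2$. For $r\ge6\Lambda^2h$, \eqref{kernel} gives
\[
\|f_r\|_2^2\le Ch^2r^{-3/2},\qquad\|\nabla f_r\|_2^2\le Ch^2r^{-5/2}.
\]
We treat $\zeta^\rho$ and $\zeta^\lambda$ separately. The first sum contributes $\delta(n(x)-n_0)$, plus centered sums of independent variables with variance at most $Ch^{3/2}$. By Burke's theorem, the second contributes centered sums of independent Poisson variables. Their variance is at most $Ct_0\|f_{n_0}\|_2^2\le Ch^{3/2}$, since $t_0\le2n_0/v$.

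For the last term, consider a site in the layer $n_0-r$ from which $x$ or $x_0$ can be reached. By $\cH(h)$ and $|Y_0|\le4h$, it contains no $B$-particle before time $t_0-C(r^++h)$. So $M^B(x,t_0)-M^B(x_0,t_0)$ coincides with the martingale that counts only the jumps made after these deterministic times. The conditional variances of that martingale add up to at most a positive combination of Poisson departure counts of $\zeta^\rho$. By Jensen's inequality, this is whp at most
\[
Ch+C\sum_{r\ge h}r\cdot h^2r^{-5/2}\le Ch^{3/2}.
\]
All three errors are therefore whp at most $Ch^{0.76}$, which proves \eqref{lin}.

If $\mathcal R$ meets the layers $n\le0$, it also contains a site $x$ of layer $1$. There $Y\le a\le\zeta^\rho(x)\le Ch^{0.6}$ at the grid times, so $L\le2h^{0.8}$ on the layers $n\le0$. Since $a\ge Y^+$, we conclude that at the grid times
\begin{equation}\label{low}
a\ge L^+-2h^{0.8}\qquad\text{on }\mathcal R.
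\end{equation}

\emph{Step 3: the front contracts.} For $w>0$, let
\[
\bar a_w(\ell)=\frac{(\ell+w)^2}{4w}\quad\text{for }|\ell|\le w,\qquad\bar a_w(\ell)=\ell^+\quad\text{otherwise}.
\]
Then $q=\partial_\ell\bar a_w\in[0,1]$, $\partial_w\bar a_w=q(1-q)$, and $\ell^+\le\bar a_w(\ell)\le\ell^++w/4$. Since $F''<0$, there is $c_0>0$ such that
\begin{equation}\label{chord}
F(\lambda+\delta q)\ge F(\lambda)+\delta vq+c_0q(1-q)\qquad(0\le q\le1).
\end{equation}

If $t_1>0$, put $w(t)=\max\{60h-c_0(t-t_1),h^{0.9}\}$, and let $t_2$ be the first grid time at which $w=h^{0.9}$. Since $\bar a_{60h}(-3h)\ge13h$, \eqref{rough} and \eqref{lin} give, on $\mathcal R$,
\begin{equation}\label{init}
a(x,t_1)\le\bar a_{w(t_1)}(L(x,t_1))+Ch^{0.8}.
\end{equation}
If $t_1=0$, put $w(t)=h^{0.9}$ and $t_2=0$. In this case $n_0\le3\Lambda h$, so $\mathcal R$ meets layer $1$. We have $a(x,0)=\delta n(x)^++O(h^{0.6})$, and \eqref{lin} at layer $1$ gives
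\begin{equation}\label{zero}
L(n,0)=\delta n+O(h^{0.8}).
\end{equation}
So \eqref{init} holds again.

Let $|x-x_0|\le2\Lambda^2h$ and $T=2\Lambda h$. For large $\Lambda$, the cone $\cC=\cC(x,5T)$ and its base lie within distance $3\Lambda^2h$ of $x_0$. On this cone, $\eta_{t_1}$ has the potential
\[
Z=\lambda n(\cdot)+G_\cC(\zeta^\lambda_{t_1}-\lambda)+a(\cdot,t_1).
\]
By \eqref{init} and \eqref{chord}, Lemma \ref{barrier} applies from time $t_1$ with
\[
\Phi(n,t)=\lambda n-F(\lambda)(t-t_1)+\bar a_{w(t)}(L(n,t))+Ch^{0.8}.
\]
The function $L$ depends on the future through $Y_0$. We therefore apply the lemma once for each possible value of $\lceil Y_0\rceil\in[-4h,4h+1]$, on the event that its hypotheses hold at time $t_1$. By \eqref{cons}, $a(x,t)-a(x,t_1)$ is the increment of $-u^\eta+u^{\zeta^\lambda}+M^A$. Hence $a\le\bar a_{w(t)}(L)+2h^{0.9}$. With \eqref{low}, we conclude that
\begin{equation}\label{close}
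|a-L^+|\le3h^{0.9}\quad\text{for }|x-x_0|\le2\Lambda^2h,\text{ at the grid times in }[t_2,t_0].
\end{equation}

\emph{Step 4: removing the misplaced particles.} Consider one of these grid times and a site $x$ with $|x-x_0|\le\frac32\Lambda^2h$.

If $L\le-h/4$ at $x$, then $a\le3h^{0.9}$ within distance $o(h)$ of $x$. So every configuration between $\zeta^\lambda$ and $\eta$ is $\lambda$-flat at $x$.

If $L\ge h/4$ at $x$, then $a=L+O(h^{0.9})$ within distance $o(h)$ of $x$. For a cone $\cC=\cC(x',r)$ in this region, with $r$ an integer, we get $G_\cC A(x')=\delta r+O(h^{0.9})$. Since $G_\cC D(x')=\delta r+O(h^{0.6})$, it follows that $G_\cC B(x')=O(h^{0.9})$. So every configuration between $\eta$ and $\zeta^\rho$ is $\rho$-flat at $x$.

Add the initial $A$-particles to $\zeta^\lambda$ one at a time. This represents each of them as a walker in an environment between $\zeta^\lambda$ and $\eta$. Remove the initial $B$-particles from $\zeta^\rho$ one at a time. This represents each of them as a walker in an environment between $\eta$ and $\zeta^\rho$. We apply Lemma \ref{many}, with $\theta=\lambda$ and with $\theta=\rho$, to $X$ and to the polynomially many $A$- and $B$-particles that are within distance $3\Lambda^2h$ of $x_0$ at time $t_1$. For $X$, the event in that lemma does not involve $x_0$. Whp no other $A$- or $B$-particle comes within distance $\Lambda^2h$ of $x_0$ during $[t_1,t_0]$.

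The properties $\cH(h)$ and $\cH(h/2)$ agree where $\dd\ge h$. Suppose that an $A$-particle, or $X$, is at $x$ at time $t$, with $\dd(x,t)<h$ and $L(x,t)\le-h/2$. During $[t_1,t]$ it stays within distance $\frac32\Lambda^2h$ of $x_0$. So $\dd\le2h$ along its trajectory, and $L>-2h$ there by $\cH(h)$.

Each block in $[t_2,t]$ at whose beginning the particle has $L\le-h/4$ is $\lambda$-regular. Over a run of such blocks of total length $s$, the value of $L$ at the particle increases by at least $\delta(v_\lambda-v)s-o(h)$. There are two cases.
\begin{itemize}
\item The particle has $L>-h/4$ at some grid time in $[t_2,t]$. Starting from the last such time, we find $L(x,t)\ge-h/4-o(h)$, a contradiction.
\item There is no such time. By \eqref{zero} this forces $t_1>0$, so $t-t_2\ge(\Lambda-61/c_0)h$. For large $\Lambda$, the value of $L$ then increases by more than $2h$ between $t_2$ and $t$, again a contradiction.
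\end{itemize}
The same argument, with $v_\rho<v$ in place of $v_\lambda>v$, shows that neither a $B$-particle nor $X$ can be at a point where $\dd<h$ and $L\ge h/2$. This proves $\cH(h/2)$.
\end{proof}

We can now finish the proof of the theorem. We may assume that $K$ is large. Outside an event of probability $C\exp(-K^c)$, the event $\mathcal G(h)$ holds for every power of two $h\ge K/4$. Let $h_1$ be the smallest power of two with $4h_1\ge\max\{K,|Y_0|\}$. By downward induction, $\cH(h_1/2)$ holds.

If $|Y_0|<K$, then \eqref{rough} with $h=2h_1$ gives $a(x_0,t_0)\le13K$. If $|Y_0|\ge K$, then $h_1/2<|Y_0|/4$. The argument of Step 1 then gives $a(x_0,t_0)=0$ if $Y_0<0$, and $b(x_0,t_0)=0$ if $Y_0>0$. Also, $\cH(h_1/2)$ at time $t_0$ excludes $A$-particles in the first case, and $B$-particles in the second, within distance $cK$ of $x_0$.

Finally, $X_{t_0}$ and $x_0$ lie on the same path, so $\dd(X_{t_0},t_0)\le\delta|N_{t_0}-n_0|$ for large $\Lambda$. If $Y_0\ge K$ and $N_{t_0}\ge n_0$, then $L(X_{t_0},t_0)=Y_0+\delta(N_{t_0}-n_0)$ violates $\cH(h_1/2)$. The case $Y_0\le-K$ is symmetric. \qed

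\section{Proof of Theorem \ref{main}}

It remains to find the fluctuations of $Y$. For $n\ge1$, fix a site $x_0$ in layer $n$, and put $t=n/v$ and $Y_n=Y(x_0,t)$. By \eqref{Yform}, $EY_n=0$.

\begin{proposition}\label{clt}
For $d=2,3$, the variable $Y_n/\sqrt{\Gamma(n)}$ converges in distribution to a centered Gaussian variable with variance $\chi(\rho)-\chi(\lambda)-\delta>0$. For $d\ge4$, $Y_n$ is bounded in $L^2$.
\end{proposition}

In the proof we write $G_0=G(\cdot,x_0)$, and we describe a space-time point $(x,s)$ by $j=n-n(x)$ and $r=t-s$. For a function $f(j,r)$, let $M^\xi[f]$ be the routing noise $M^\xi(x_0,t)$ with each jump weighted by $f$. Put $\epsilon_n=n^{1/8}$ if $d=2$ and $\epsilon_n=1$ if $d\ge3$.

\begin{lemma}\label{linear}
Let $\theta\in\{\lambda,\rho\}$ and $\zeta=\zeta^\theta$. Up to an error of norm $O(\epsilon_n)$ in $L^2$,
\[
u^\zeta(x_0,t)-F(\theta)t=\sum_{x:\,j<v_\theta t}G_0(x)(\zeta_0(x)-\theta)+M^\zeta[\mathbf 1\{j<v_\theta r\}].
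\]
\end{lemma}

\begin{proof}
Let $\Pi_r$ be a Poisson variable of mean $v_\theta r$. Put $f(j,r)=P(\Pi_r>j)$ and $Q_r(x)=G_0(x)P(\Pi_r=j)$. Then $\sum_xQ_r(x)=1$ and $\|Q_r\|_2^2\le C(1+r)^{-d/2}$.

The process $\sum_xG_0(x)f(j,t-s)\zeta_s(x)$ vanishes at $s=t$. Between jumps its derivative is $-v_\theta\sum_xQ_r(x)\zeta_s(x)$. A jump from $x\neq x_0$ changes it by $f(j-1,r)(G_0(x+e)-G_0(x))+Q_r(x)$, and a jump from $x_0$ changes it by $Q_r(x_0)-1$. Therefore
\begin{align*}
u^\zeta(x_0,t)-F(\theta)t={}&\sum_xG_0(x)f(j,t)(\zeta_0(x)-\theta)+M^\zeta[f(j-1,r)]\\
&+M'+\int_0^t\sum_xQ_{t-s}(x)\,\hat g(\zeta_s(x))\,ds.
\end{align*}
Here $\hat g(m)=g(m)-F(\theta)-v_\theta(m-\theta)$, and $M'$ is a martingale of variance $F(\theta)\int_0^t\|Q_r\|_2^2dr=O(\epsilon_n^2)$. By \eqref{omega} and Poisson tail bounds, replacing $f$ by the indicator in the first line costs a variance of at most $C+C\int_0^t(1+r)^{-d/2}dr=O(\epsilon_n^2)$.

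We estimate the integral by a Boltzmann--Gibbs argument in the spirit of \cite{GJS}. Let $\partial_x\varphi$ be the change of a function $\varphi$ when a particle is added at $x$. The Dirichlet form is
\[
\mathcal D(\varphi)=\frac{F(\theta)}2\sum_{x,e}p(e)\,E(\partial_x\varphi-\partial_{x+e}\varphi)^2.
\]
We use the Kipnis--Varadhan inequality in its nonreversible, time-dependent form \cite{CLO}:
\begin{equation}\label{kv}
E\Big(\int_0^TV(s,\zeta_s)\,ds\Big)^2\le C\int_0^T\sup_\varphi\frac{E[V(s,\cdot)\varphi]^2}{\mathcal D(\varphi)}\,ds.
\end{equation}
After truncating the sums, we only need it for a finite set of sites with Poisson input, by Burke's theorem.

Write $\nu$ for the marginal of $\nu_\theta$, and let $U(m)=\sum_{l>m}\hat g(l)\nu(l)/\nu(m)$. Then $|U(m)|\le C(1+m)$. Put $U_x=U(\zeta(x))$ and $\psi_x=g(\zeta(x))/F(\theta)-1$. Summation by parts gives
\[
E[\hat g(\zeta(x))\varphi]=E[U_x\,\partial_x\varphi],\qquad E[U_x\psi_{x'}\varphi]=E[U_x\,\partial_{x'}\varphi]\quad(x'\ne x).
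\]
In particular $EU_x=E[\hat g(\zeta(x))\zeta(x)]=F(\theta)-v_\theta\chi(\theta)=0$.

Fix an integer $\ell\ge1$, and write $i=n(x')-n(x)$. Split $\sum_xQ_r(x)\hat g(\zeta(x))=V_1+V_2$, where
\[
V_2=\frac1\ell\sum_xQ_r(x)U_x\sum_{x':\,1\le i\le\ell}G(x,x')\psi_{x'}.
\]
The terms of $V_2$ are orthogonal and $\Gamma(\ell)\le C\sqrt\ell$, so $EV_2^2\le C\ell^{-3/2}\|Q_r\|_2^2$. By telescoping over $i$,
\[
E[V_1\varphi]=\sum_{x',e}p(e)\,E\Big[(\partial_{x'}\varphi-\partial_{x'+e}\varphi)\sum_{x:\,0\le i<\ell}\Big(1-\frac i\ell\Big)Q_r(x)G(x,x')U_x\Big].
\]
The $U_x$ are independent and centered. So the Cauchy--Schwarz inequality gives $E[V_1\varphi]^2\le C\ell^{1/2}\|Q_r\|_2^2\,\mathcal D(\varphi)$.

For $R\le r\le2R$, take $\ell=\lceil\sqrt R\rceil$. Use \eqref{kv} for $V_1$ and the triangle inequality for $V_2$. This part of the integral has second moment at most
\[
C(R\ell^{1/2}+R^2\ell^{-3/2})R^{-d/2}\le CR^{5/4-d/2}.
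\]
The range $r\le1$ contributes $O(1)$. Adding the $L^2$ norms over dyadic $R\le t$ gives $O(\epsilon_n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{clt}]
The region $j<vr$ is the region $n(x)>vs$, ahead of the macroscopic shock. We write
\[
M^A(x_0,t)=M^{\zeta^\rho}[\mathbf 1\{j<vr\}]-M^{\zeta^\lambda}[\mathbf 1\{j<vr\}]+\mathcal E_n,
\]
where $\mathcal E_n=M^A[\mathbf 1\{j\ge vr\}]-M^B[\mathbf 1\{j<vr\}]$ comes from the misplaced jumps. By \eqref{Yform} and Lemma \ref{linear}, $Y_n=Y_n^*+\mathcal E_n+O(\epsilon_n)$ in $L^2$, where
\begin{align*}
Y_n^*={}&\sum_{v_\rho t\le j<vt}G_0(x)(\zeta_0^\rho(x)-\rho)+M^{\zeta^\rho}[\mathbf 1\{v_\rho r\le j<vr\}]\\
&+\sum_{vt\le j<v_\lambda t}G_0(x)(\zeta_0^\lambda(x)-\lambda)+M^{\zeta^\lambda}[\mathbf 1\{vr\le j<v_\lambda r\}].
\end{align*}
The four terms are orthogonal. By \eqref{omega}, the first line has variance
\[
\chi(\rho)\,[\Gamma(vt)-\Gamma(v_\rho t)]+F(\rho)\Big[\frac{\Gamma(v_\rho t)}{v_\rho}-\frac{\Gamma(vt)}v\Big]+O(1).
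\]
Since $F(\rho)=\chi(\rho)v_\rho$, this equals $\chi(\rho)(1-v_\rho/v)\Gamma(n)+O(1)$. In the same way, the second line has variance $\chi(\lambda)(v_\lambda/v-1)\Gamma(n)+O(1)$. Both coefficients are positive, and their sum is $\chi(\rho)-\chi(\lambda)-\delta$.

Reveal the initial occupations one at a time, and then run the dynamics. This makes $Y_n^*$ the final value of a martingale whose increments have uniformly bounded exponential moments, the dynamical ones being bounded by one. Its predictable quadratic variation has a deterministic part coming from the initial occupations. The rest is a time integral of sums of terms $\omega(x,x_0)g(\zeta_s^\theta(x))$ over $j\ge v_\rho r$. By \eqref{kernel} and \eqref{omega}, the integrand has standard deviation at most $C(1+r)^{-1/2-3k/4}$, which is integrable. So the quadratic variation has bounded variance. For $d=2,3$ we have $\Gamma(n)\to\infty$, and the martingale central limit theorem applies to $Y_n^*/\sqrt{\Gamma(n)}$.

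We now bound $\mathcal E_n$, and this is where the sharpness of the front is used. Put $m_n=Ea(x_0,n/v)$, which equals $Eb(x_0,n/v)$ and is at most $\delta n$. Let $\bar m_n=\max_{1\le l\le n}m_l$. Consider a site of layer $l\ge1$. The expected number of $A$-departures from it after time $l/v$ is at most $m_l$, and the expected number of $B$-departures before that time is $m_l$. There are no misplaced jumps from the layers $l\le0$. So \eqref{omega} gives $E\mathcal E_n^2\le2\bar m_n$.

On the other hand, $a=Y^++\min\{a,b\}$, and $E\min\{a,b\}\le C$ by Theorem \ref{sharp}. Hence
\[
\bar m_n\le C+\max_{l\le n}\|Y_l\|_2\le C\sqrt{\Gamma(n)}+C\sqrt{\bar m_n}.
\]
It follows that $\bar m_n\le C\sqrt{\Gamma(n)}$ and $\|\mathcal E_n\|_2\le C\Gamma(n)^{1/4}$. For $d=2,3$, both this bound and $\epsilon_n$ are $o(\sqrt{\Gamma(n)})$. For $d\ge4$, all the terms are bounded.
\end{proof}

We conclude the proof of the theorem. Let $t$ now be arbitrary, and let $x$ be a site of layer $n$. By \eqref{Yform}, Burke's theorem and \eqref{omega},
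\begin{equation}\label{shift}
\|Y(x,t)-Y(x,n/v)-\delta(n-vt)\|_2\le C|n-vt|^{1/2}.
\end{equation}
The law of $Y(x,t)$ is the same for a fixed $x$ and for $x=S_n$.

For (i), take $n=\lfloor vt+z\sigma_t\rfloor$. By Proposition \ref{clt} and \eqref{shift}, $Y(x,t)/(\delta\sigma_t)$ converges in distribution to a Gaussian variable with mean $z$ and variance one. Take $K=\sigma_t^{1/2}$. Then $P(Y\ge K)\to\mathcal N(z)$ and $P(Y\le-K)\to1-\mathcal N(z)$, and Theorem \ref{sharp} gives the limit law of $N_t$.

Let $\varphi$ be a bounded local function. By translation invariance, the mean of $\varphi$ at $x$ equals the mean of the average of its translates to the sites of layer $n$ within distance $cK/2$ of $x$. By Theorem \ref{sharp}, with probability tending to one this average coincides with the same average for $\zeta^\rho_t$ or for $\zeta^\lambda_t$, according to the sign of $Y(x,t)$. These two averages converge in probability to $\nu_\rho(\varphi)$ and $\nu_\lambda(\varphi)$. This proves (i).

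For (ii), take $n=\lfloor vt\rfloor\pm R$, with $R$ large and $t\ge CR$. By Proposition \ref{clt}, \eqref{shift} and Chebyshev's inequality, $\pm Y(x,t)\ge\delta R/2$ except with probability $C/R$. Theorem \ref{sharp} with $K=\delta R/2$ gives both claims. \qed

\section{Proof of Theorem \ref{fan}}

Let $\eta$ now denote the process of Theorem \ref{fan}. Put $h'=h^{1-\alpha/3}$, and let $\theta$ range over a grid of $[\lambda,\rho]$ of mesh at most $1/h$ that contains the endpoints.

Consider a walker in $\zeta^\theta$ started at a given site and time. Whp all its blocks during a time $2h$ are $\theta$-regular. By Lemma \ref{many}, whp its number of steps satisfies
\begin{equation}\label{eq}
|W(s)-v_\theta s|\le h'\qquad\text{for all }s\le2h.
\end{equation}

Start a process from $\zeta_0^\rho$ on the layers $n\le0$ and from $\zeta_0^\theta$ on the layers $n\ge1$. It dominates both $\eta$ and $\zeta^\theta$. Its excess over $\zeta^\theta$ consists of walkers that start in the layers $n\le0$ and move in environments at least as large as $\zeta^\theta$. By (M), \eqref{eq} and the speed bound, whp
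\[
\eta_s(x)\le\zeta^\theta_s(x)\qquad\text{if }s\le2h,\ |x|\le h^2,\ n(x)>v_\theta s+h'.
\]
Starting instead from $\zeta^\theta_0$ on the layers $n\le0$ and from $\zeta^\lambda_0$ on the layers $n\ge1$, we obtain in the same way that whp $\eta_s(x)\ge\zeta^\theta_s(x)$ if $s\le2h$, $|x|\le h^2$ and $n(x)<v_\theta s-h'$.

Whp $N_h\le2h$, and \eqref{eq} holds for all the walkers in $\zeta^\theta$ started at time $h$ from the sites $S_n$, $n\le2h$, with the path and clocks of $X$. Suppose that $N_h>v_\theta h+2h'$. Then the one started at $X_h$ stays in the region where $\eta\le\zeta^\theta$. By (M), $X$ remains at least as far along the path, so $N_s\ge v_\theta s$ for $h\le s\le2h$. Likewise, $N_h<v_\theta h-2h'$ implies $N_s\le v_\theta s$ for $h\le s\le 2h$.

Since $\zeta^\lambda\le\eta\le\zeta^\rho$, we also have $v_\rho s-h'\le N_s\le v_\lambda s+h'$ for $s\le2h$, whp. Choosing $\theta$ so that $v_\theta$ lies just below or just above $N_h/h$, we conclude that whp
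\[
\sup_{h\le s\le2h}\Big|\frac{N_s}s-\frac{N_h}h\Big|\le Ch^{-\alpha/3}.
\]
The Borel--Cantelli lemma along the powers of two gives $N_t=Ut+O(t^{1-\alpha/3})$ almost surely, with $U\in[v_\rho,v_\lambda]$. Since $X_t=S_{N_t}$, the last claim follows from the law of large numbers for $S$. \qed

\begin{thebibliography}{99}

\bibitem{ACG} A. Aggarwal, I. Corwin, P. Ghosal, \emph{The ASEP speed process}, Adv. Math. 422 (2023).

\bibitem{ACJL} F. Alexander, Z. Cheng, S. Janowsky, J. Lebowitz, \emph{Shock fluctuations in the two-dimensional asymmetric simple exclusion process}, J. Stat. Phys. 68 (1992).

\bibitem{ABGM} G. Amir, O. Busani, P. Gon\c{c}alves, J. Martin, \emph{The TAZRP speed process}, Ann. Inst. H. Poincar\'e Probab. Statist. 57 (2021).

\bibitem{A} E. Andjel, \emph{Invariant measures for the zero range process}, Ann. Probab. 10 (1982).

\bibitem{BKS} M. Bal\'azs, J. Komj\'athy, T. Sepp\"al\"ainen, \emph{Microscopic concavity and fluctuation bounds in a class of deposition processes}, Ann. Inst. H. Poincar\'e Probab. Statist. 48 (2012).

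\bibitem{BN} M. Bal\'azs, A. L. Nagy, \emph{How to initialize a second class particle?}, Ann. Probab. 45 (2017).

\bibitem{BS} G. Barles, P. Souganidis, \emph{Convergence of approximation schemes for fully nonlinear second order equations}, Asymptotic Anal. 4 (1991).

\bibitem{vB} H. van Beijeren, \emph{Fluctuations in the motions of mass and of patterns in one-dimensional driven diffusive systems}, J. Stat. Phys. 63 (1991).

\bibitem{BD} A. Bufetov, A. Dordzhiev, \emph{Second-class particle in ASEP. Rarefaction fan}, arXiv:2611.23191.

\bibitem{CLO} C.-C. Chang, C. Landim, S. Olla, \emph{Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$}, Probab. Theory Related Fields 119 (2001).

\bibitem{DF} P. Diaconis, W. Fulton, \emph{A growth model, a game, an algebra, Lagrange inversion, and characteristic classes}, Rend. Sem. Mat. Univ. Politec. Torino 49 (1991).

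\bibitem{EW} S. Edwards, D. Wilkinson, \emph{The surface statistics of a granular aggregate}, Proc. Roy. Soc. London A 381 (1982).

\bibitem{F} P. A. Ferrari, \emph{Shock fluctuations in asymmetric simple exclusion}, Probab. Theory Related Fields 91 (1992).

\bibitem{FF} P. A. Ferrari, L. R. Fontes, \emph{Shock fluctuations in the asymmetric simple exclusion process}, Probab. Theory Related Fields 99 (1994).

\bibitem{FK} P. A. Ferrari, C. Kipnis, \emph{Second class particles in the rarefaction fan}, Ann. Inst. H. Poincar\'e Probab. Statist. 31 (1995).

\bibitem{FKS} P. A. Ferrari, C. Kipnis, E. Saada, \emph{Microscopic structure of travelling waves in the asymmetric simple exclusion process}, Ann. Probab. 19 (1991).

\bibitem{G} P. Gon\c{c}alves, \emph{On the asymmetric zero-range in the rarefaction fan}, J. Stat. Phys. 154 (2014).

\bibitem{GJS} P. Gon\c{c}alves, M. Jara, M. Simon, \emph{Second order Boltzmann--Gibbs principle for polynomial functions and applications}, J. Stat. Phys. 166 (2017).

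\bibitem{K} F. Kelly, \emph{Reversibility and Stochastic Networks}, Wiley, 1979.

\bibitem{LBG} G. Lawler, M. Bramson, D. Griffeath, \emph{Internal diffusion limited aggregation}, Ann. Probab. 20 (1992).

\bibitem{MG} T. Mountford, H. Guiol, \emph{The motion of a second class particle for the TASEP starting from a decreasing shock profile}, Ann. Appl. Probab. 15 (2005).

\bibitem{R91} F. Rezakhanlou, \emph{Hydrodynamic limit for attractive particle systems on $\Z^d$}, Comm. Math. Phys. 140 (1991).

\bibitem{R95} F. Rezakhanlou, \emph{Microscopic structure of shocks in one conservation laws}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995).

\bibitem{W} W. D. Wick, \emph{A dynamical phase transition in an infinite particle system}, J. Stat. Phys. 38 (1985).

\end{thebibliography}

\end{document}
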